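\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}
\title{Intensity Statistics of All Reverberant Fields\\ in a Weakly Disordered Cavity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We derive the crossover between Porter--Thomas and Rayleigh statistics from the wave equation, without assuming random phases or a random-matrix cavity. The cavity is a periodic lattice with weak Gaussian disorder, and its size is any fixed multiple of the mean free path. In two dimensions we prove that, in a single typical sample, \emph{every} field whose linewidth is small compared with the scattering rate has the Pnini--Shapiro distribution, at one point and at any number of points. The excitation may be chosen after the disorder is known. The condition on the linewidth is sharp. In higher dimensions we prove the same Gaussian form, but do not exclude that energy is concentrated on a vanishing fraction of the volume.
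\end{abstract}
PACS numbers: 42.25.Dd, 05.45.Mt
\bigskip

The field inside a disordered cavity forms a speckle pattern, whose simplest characteristic is the histogram of the intensity $I=|\psi|^2$. A standing wave in a sealed cavity is expected to follow the Porter--Thomas law, and a wave in a widely open system the Rayleigh law. Pnini and Shapiro \cite{PS} joined these limits, for unit mean intensity, by the family
\begin{equation}
P_\delta(I)=\frac{1}{\sqrt{2\delta}}\,e^{-I/2\delta}\,
I_0\!\left(\frac{I\sqrt{1-2\delta}}{2\delta}\right),\qquad 0<\delta\le\tfrac12 ,
\label{PS}
\end{equation}
with the Porter--Thomas law as the limit $\delta=0$. They obtained Eq.~(\ref{PS}) and its two-point version by postulating that the field is a sum of standing and traveling plane waves with independent phases.

Later work represented the cavity by a random matrix. In that model $\delta$ fluctuates from one field to another \cite{Brouwer}, as has been observed \cite{Kim}, and exact ensemble distributions are available \cite{FS}. Gaussian statistics has also been proved for a prescribed incident wave, in paraxial propagation \cite{BN} and in chaotic dynamics with a random perturbation \cite{IV}. For the Anderson model on a square torus the eigenfunctions are expected to be Gaussian waves. M\'esz\'aros and Vir\'ag \cite{MV} proved a result of this kind with the disorder replaced by a full random matrix.

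An experiment, however, is done on one sample, and the frequency and the phases of the sources can be adjusted after the sample has been measured. Independence of phases then has no justification. Indeed, in free space a shaped wavefront can produce non-Rayleigh speckle \cite{BC}. In this letter we show that in a weakly disordered planar cavity no such adjustment can defeat Eq.~(\ref{PS}), provided the wave is scattered many times before it is lost.

We take the wave equation on the torus $(\mathbb Z/L\mathbb Z)^d$, with $d\ge2$ and $n=L^d$ sites:
\begin{equation}
(H-E)\psi=j,\qquad H=-\nabla^2+\lambda V .
\label{model}
\end{equation}
The $V_x$ are independent standard Gaussian variables, and $-\nabla^2$ has the symbol $\omega(k)=\sum_i(2-2\cos k_i)$. The squared wave number $E\in(0,2)$ is fixed, so that $\omega$ is uniformly convex near the surface $\omega=E$. The scattering rate is of order $\gamma=\lambda^2$. Throughout, $\lambda\to0$ and $L\gamma\to\kappa\in(0,\infty)$.

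The term $j$ collects all sources, openings and absorbers, and it may depend on $\psi$ and on $V$ in any way. If the waves emitted by $j$ were absorbed after about one mean free time, they would produce the direct field
\begin{equation}
\psi_{\rm dir}=(H-E-i\gamma)^{-1}(H-E)\psi .
\end{equation}
Let $\langle\cdot\rangle$ denote the average over sites, and let $\|\psi\|^2=\langle|\psi|^2\rangle$. Fix any sequence $\eps_\lambda\to0$. We call a complex field \emph{reverberant} if
\begin{equation}
\|\psi\|=1,\qquad \|\psi_{\rm dir}\|\le\eps_\lambda .
\label{rev}
\end{equation}
Every normalized superposition of eigenfunctions within $\eps_\lambda\gamma$ of $E$ is reverberant. For comparison, a window of width $\gamma$ contains of order $L^{d-1}$ levels. We show below that fields excited through point contacts are reverberant as well.

Let $\mathcal L_\psi$ be the law of the pattern $(\psi(x+z))_{z\in\mathbb Z^d}$ seen from a uniformly chosen site $x$. No disorder average enters this definition. Define the density of states $\nu$, a probability measure $\mu$ and a correlation function $f$ by
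\begin{equation}
\nu\,d\mu(k)=\delta(\omega(k)-E)\frac{d^dk}{(2\pi)^d},\qquad f(z)=\int\cos(k\cdot z)\,d\mu(k).
\end{equation}
For long waves in the plane, $f(z)\approx J_0(\sqrt E|z|)$. Identify $\mathbb C$ with $\mathbb R^2$. For a real $2\times2$ matrix $\Sigma\ge0$, let $\mathcal G_\Sigma$ be the law of the centered Gaussian field with covariance $\Sigma f(z-z')$. Let $\Sigma(\psi)$ be the matrix of spatial second moments of $(\Re\psi,\Im\psi)$, and let ``dist'' be a metric for weak convergence.

\medskip
\noindent\textbf{Theorem.} \emph{For $d=2$,
\begin{equation}
\sup_{\psi\ {\rm reverberant}}\operatorname{dist}\big(\mathcal L_\psi,\mathcal G_{\Sigma(\psi)}\big)\longrightarrow0
\quad\text{in probability.}
\label{main}
\end{equation}
For $d\ge3$ the same holds for the distance from $\mathcal L_\psi$ to the set $\{\mathcal G_\Sigma:\Tr\Sigma\le1\}$. Both statements fail if $\eps_\lambda$ is replaced by any positive constant.}
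\medskip

The eigenvalues of $\Sigma(\psi)$ are $(1\pm|\langle\psi^2\rangle|)/2$. Hence $\mathcal G_{\Sigma(\psi)}$ is, up to a constant phase, the field postulated in Ref.~\cite{PS}, with
\begin{equation}
\delta=\tfrac12\big(1-|\langle\psi^2\rangle|^2\big).
\label{delta}
\end{equation}
Thus Eq.~(\ref{main}) gives the histogram (\ref{PS}) and all joint distributions at fixed separations. The special case $\delta=0$ is Berry's random wave law \cite{Berry} for every real eigenfunction in the window.

The proof starts with estimates for the Green's function. We then select the least Gaussian field by an exponential weight and integrate by parts in the disorder. This gives an identity which characterizes $\mathcal G_\Sigma$, in the manner of Stein \cite{Stein}. The selection produces an error of order one, but the main terms can be made logarithmically large. A separate argument fixes $\Sigma$ in two dimensions.

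We measure energy in units of $\gamma$ and write
\[
D=\frac{\omega(k)-E}{\gamma},\quad h=D+\frac V\lambda,\quad g(\zeta)=(h-\zeta)^{-1},\quad N=n\gamma,\quad \tr=\frac1N\Tr .
\]
Let $P$ project on the shell $|D|\le K$, let $Q=1-P$, and let $\Pi_\eps$ be the spectral projection on $|h|\le\eps$. The unnormalized scalar product and norm are $(a,b)$ and $\|a\|_2$. The unit vector at site $y$ is $1_y$, and $e_q$ is multiplication by $e^{iq\cdot x}$. Auxiliary parameters, such as a large $K$ and $0<\eps\le1$, stay fixed as $\lambda\to0$, and inequalities are meant for small $\lambda$. Constants $C,c$ may depend on $d,E,\kappa$ and on test functions. Other dependence is shown by subscripts. An event is \emph{very likely} if its failure probability decays faster than any power of $\lambda$.

Let us first count the wave vectors in the shell. Their spacing is of order $\gamma$, so upper bounds follow by comparison with volumes. At most $CNT$ of them have $|D|\le T$, for $T\ge1$. For $1\le T\le\gamma^{-1/8}$,
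\begin{equation}
r_T(q):=\#\{k:|D(k)|\le T,\ |D(k+q)|\le T\}\le CNT\,(T\gamma/|q|)^{1/2}.
\label{overlap}
\end{equation}
Indeed, for small $q$ the function $[\omega(k+q)-\omega(k)]/|q|$ on an energy surface has gradient bounded below near its zeros, by convexity. For the other $q$, the two surfaces either cross or touch externally, and such a contact is quadratic.

For smooth compactly supported $F$ we also have
\begin{equation}
\frac1N\sum_kF(D(k))e^{ik\cdot x}=\nu f(x)\int F(t)\,dt+o(1),\qquad \lim_{|x|\to\infty}f(x)=0,
\label{weyl}
\end{equation}
uniformly for $|x_i|\le L/2$. This is Poisson summation: by stationary phase, the term at $y\in x+L\mathbb Z^d$ is at most $C_F(1+|y|)^{-(d-1)/2}(1+\gamma|y|)^{-2d}$. In particular the points $(D(k),k)$, with weights $1/N$, become distributed as $\nu\,dt\,d\mu$.

It follows that $\tr(D-\zeta)^{-1}$ tends to a constant $m_0$ with $\Im m_0=\pi\nu$, locally uniformly for $\Im\zeta>0$. To see this, cut smoothly at $|D|\sim T$. Equation (\ref{weyl}) applies inside, and outside the Riemann sum differs from its integral by $O(1/T)$. By Rouch\'e's theorem, the equations
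\[
g_0(\zeta)=(D-\zeta-m)^{-1},\qquad m=\tr g_0
\]
then have a solution $m(\zeta)\to m_0$. The lower half-plane is treated by conjugation. Below, $\zeta=\pm iw$ with $\eps\le w\le1$.

Next we compare $g$ with its non-crossing approximation, using the results of Bandeira, Boedihardjo and van Handel \cite{BBH}. Let $X=A_0+\sum_iV_iA_i$ be Hermitian of size $M$. Obtain $X_\fr$ by replacing the Gaussian variables $V_i$ with $l_i+l_i^*$. Here the $l_i$ are free creation operators, so $l_i^*l_j=\delta_{ij}$ and $l_i^*$ kills the vacuum. Put
\[
\sigma^2=\Big\|\sum_{i\ge1}A_i^2\Big\|,\qquad \mathsf v^2=\sup_{\|B\|_\HS\le1}\sum_{i\ge1}|\Tr A_iB|^2 .
\]
Theorem 2.1 of Ref.~\cite{BBH} implies that, with probability at least $1-e^{-t^2}$, the spectrum of $X$ lies within $C[(\mathsf v\sigma)^{1/2}\ln^{3/4}M+\mathsf vt]$ of that of $X_\fr$. By its Theorem 2.8, $\E(X-i\eta)^{-1}$ differs in norm from the vacuum average of $(X_\fr-i\eta)^{-1}$ by at most $\mathsf v^2\sigma^2\eta^{-5}$. For $A_0=0$ one also has the Khintchine inequalities $\|X_\fr\|\le2\sigma$ and $\E\|X\|\le C\sigma\sqrt{\ln M}$.

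We apply these results to $Y=\Theta V\Theta/\lambda$, where $\Theta=(1+|D|)^{-1/2}$. Here $\sigma^2\le\tr\Theta^2\le C|\ln\lambda|$. The Fourier components of $V$ with $|q|\le\lambda$ have $\sigma^2\le C\lambda|\ln\lambda|$. By the Khintchine inequalities and Gaussian concentration, their part of $Y_\fr$, and very likely of $Y$, has norm at most $\lambda^c$. The matrices $\Theta e_q\Theta$ are mutually orthogonal, so the remaining components have
\[
\mathsf v^2=\max_{|q|>\lambda}\frac1N\sum_k\Theta^2(k)\Theta^2(k+q)
\le\max_{|q|>\lambda}\frac{r_T(q)}N+\frac{2\tr\Theta^2}{T}\le\lambda^c,
\]
on taking $T=\gamma^{-1/8}$.

This gives a comparison rule. Call a quantity \emph{moderate} if it is bounded by a power of $|\ln\lambda|$. Let $\mathcal A=A_0+\sum_iB_iYB_i'$ be a block matrix of size $O(n)$, with a bounded number of terms and deterministic coefficients of moderate norm. \emph{If $\|\mathcal A_\fr^{-1}\|$ is moderate, then very likely so is $\|\mathcal A^{-1}\|$. Moreover, the matrix element of $\mathcal A^{-1}$ between two given unit vectors is very likely within $\lambda^c$ of the corresponding vacuum element of $\mathcal A_\fr^{-1}$.}

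To prove the rule, pass to the Hermitian matrix with off-diagonal blocks $\mathcal A,\mathcal A^*$ and discard the components $|q|\le\lambda$. The spectral inclusion gives the first assertion. For the second, shift the matrix by $i\eta$, with $\eta$ a sufficiently small power of $\lambda$. This changes the inverse by $\eta$ times a moderate factor. The mean is then given by Theorem 2.8. The matrix element concentrates around it, because its Lipschitz constant in $V$ is at most $\mathsf v\eta^{-2}$ times a moderate factor.

The free model is solvable. We have $h_\fr=D+\ell+\ell^*$, where $\ell=\lambda^{-1}\sum_y1_y1_y^T\otimes l_y$ obeys $\ell^*A\ell=\gamma^{-1}\operatorname{diag}A$. Therefore $h_\fr-\zeta=(1+\ell^*g_0)g_0^{-1}(1+g_0\ell)$, and
\begin{equation}
g_\fr=\sum_{r,s\ge0}(-g_0\ell)^r\,g_0\,(-\ell^*g_0)^s,\qquad
\|g_0\ell\|^2=\|\ell^*g_0\|^2=\tr|g_0|^2=\frac{|\Im m|}{|\Im m|+w}.
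\label{fock}
\end{equation}
The series converges geometrically, uniformly in $\lambda$. The operator $\Theta^{-1}g_0\Theta^{-1}$ is bounded and $\|\Theta^{-1}g_0\ell\|^2\le C|\ln\lambda|$, so $\Theta^{-1}g_\fr\Theta^{-1}$ has moderate norm. The rule therefore applies to $\Theta(h-\zeta)\Theta$. For deterministic $a,b$, very likely,
\begin{equation}
|(a,gb)-(a,g_0b)|\le\lambda^c\,\|\Theta a\|_2\|\Theta b\|_2 .
\label{local}
\end{equation}
Note that $\|\Theta1_y\|_2^2\le C\gamma|\ln\lambda|$. A union bound, with a fine grid in $w$, makes this and the following estimates simultaneous in $w$ and in all sites.

We also need to restrict $g$ to the shell in operator norm. For $\zeta=i\eps$, let $g_K$ be the inverse of $P(h-\zeta-\tr Qg_0)P$ on the range of $P$, extended by zero. Since $\Im\tr Qg_0\ge0$, we have $\|g_K\|\le1/\eps$. We claim that, very likely,
\begin{equation}
\|g(i\eps)-g_K\|\le C_\eps K^{-1/2},\qquad \|Qg(\pm iw)\|\le CK^{-1/2}/w .
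\label{shell}
\end{equation}
The second bound follows from the first at $\eps=1$, because $Qg_K=0$ and $\|(h-i)g(\pm iw)\|\le1/w$.

In the free model, $g_K$ is the series (\ref{fock}) with $g_0$ replaced by $Pg_0$. Each factor changes by $O(K^{-1/2})$, since $\|Qg_0\ell\|^2=\tr Q|g_0|^2\le C/K$. So the first bound holds there, with some right side $\tau$. To transfer it, write $g-g_K=B\mathcal A^{-1}B^*$. Here $B=(\Theta,P)$, and $\mathcal A$ is block diagonal with blocks $\Theta(h-\zeta)\Theta$ and $-g_K^{-1}$. A number $t>0$ is a singular value of $g-g_K$ exactly when
\[
\begin{pmatrix}B^*B/t&\mathcal A\\ \mathcal A^*&B^*B/t\end{pmatrix}
\]
is singular. For $t\ge2\tau$ the free version of this matrix has a moderate inverse, by the Woodbury formula. The rule, applied on a grid in $t$ of spacing $\lambda$, excludes singular values between $2\tau$ and the trivial bound $2/\eps$. This proves Eq.~(\ref{shell}).

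The last estimate expresses the ergodicity of the cavity. Let $T_z$ be the translation with symbol $s=e^{ik\cdot z}$. For a function $\phi$ on the torus, acting by multiplication, put
\[
(\mathcal M\phi)(y)=\gamma^{-1}\big(Pg(\zeta)\,\phi\,T_z\,g(i\eps)\big)_{yy},\qquad
m_K=\nu\int_{-K}^K\frac{dt}{t-m_0},\qquad p=\Im m_K>0 .
\]
We claim that, very likely, for all $\phi$ at once,
\begin{equation}
\|\mathcal M\phi-t_*\langle\phi\rangle\|\le C\|\phi\|,\qquad
t_*=\begin{cases}0,&\zeta=iw,\\ 2pf(z)/(w+\eps),&\zeta=-iw.\end{cases}
\label{erg}
\end{equation}
It is essential that $C$ does not depend on $\eps$.

Consider first the finitely many modes $\phi=e_q$ with $|q|\le J\gamma$. Write $\zeta'=i\eps$, $g'=g(\zeta')$ and $g_0'=g_0(\zeta')$. Apply the rule to the triangular block matrix with diagonal $\Theta(h-\zeta)\Theta$, $\Theta(h-\zeta')\Theta$ and corner $-\Theta e_qT_z\Theta$. By Eq.~(\ref{fock}), the vacuum average of $g_\fr e_qT_zg_\fr'$ is the ladder $\sum_rg_0(\ell^*g_0)^re_qT_z(g_0'\ell)^rg_0'$. Hence $\mathcal Me_q=t_qe_q+o(1)$, where
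\[
t_q=[P_qs]+\frac{[P_q]\,[s]}{1-[1]},\qquad
[F]=\frac1N\sum_kg_0(k+q)F(k)g_0'(k),\qquad P_q(k)=P(k+q).
\]
All these brackets have modulus at most one, by the Cauchy--Schwarz inequality. For $\zeta=iw$, Eq.~(\ref{weyl}) and contour integration give $[1]\to0$, so $t_q$ is bounded. For $\zeta=-iw$ they give
\[
[s]=\int\frac{2\pi\nu\,e^{ik\cdot z}\,d\mu(k)}{2\pi\nu+w+\eps-iq\cdot\nabla\omega(k)/\gamma}+o(1),
\]
and $[1]$ is the case $z=0$. If $q\ne0$, then $|q|/\gamma\ge c$, so $\Re[1]\le1-c$ and $t_q$ is again bounded. If $q=0$, then $[s]/(1-[1])\to2\pi\nu f(z)/(w+\eps)$ and $[P_0]=p/\pi\nu+O(w)$. Thus $t_0=t_*+O(1)$.

Now let $\phi$ contain only modes with $|q|>J\gamma$. For any function $u$ we have $\langle u\mathcal M\phi\rangle=\tr(uPg\phi T_zg')$ and $\|uP\|_\HS^2\le CKN\|u\|^2$. Therefore $\|\mathcal M\phi\|\le C(K/N)^{1/2}\|g\phi T_zg'\|_\HS$. With projections $P',Q'$ at a second cutoff $K'$,
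\begin{align*}
\|g\phi T_zg'\|_\HS&\le\eps^{-2}\|P'\phi P'\|_\HS+\|gQ'\|\,\|\phi T_zg'\|_\HS+\|gP'\phi\|_\HS\|Q'g'\|\\
&\le C_\eps\Big(\max_{|q|>J\gamma}r_{K'}(q)+N/K'\Big)^{1/2}\|\phi\| .
\end{align*}
We used Eq.~(\ref{shell}), and the bounds $\|g'1_x\|_2^2,\ \|gP'1_x\|_2^2\le C\gamma/\eps$. These follow from Eq.~(\ref{local}) and $g^*g=\Im g/\Im\zeta$. By Eq.~(\ref{overlap}), taking first $K'$ and then $J$ large gives $\|\mathcal M\phi\|\le\|\phi\|$. This proves Eq.~(\ref{erg}).

We come to the main step. Fix a finite set $Z\subset\mathbb Z^d$ containing $0$, and real test functions $u,v\in C_c^\infty(\mathbb C^Z)$. Evaluated on $(\psi(x+z))_{z\in Z}$, they become functions of $x$. Let $\nabla_zv\in\mathbb R^2=\mathbb C$ be the gradient in the variable $\psi(x+z)$, and put
\begin{equation}
\mathcal Dv=\sum_{z\in Z}f(z)\nabla_zv,\qquad
S(\psi)=\langle\mathcal Dv\rangle\cdot\langle u\psi\rangle-\langle\mathcal Du\rangle\cdot\langle v\psi\rangle ,
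\end{equation}
where the dot is the scalar product of $\mathbb R^2$. The functional $S$ is bounded and is Lipschitz in $\|\cdot\|$. We shall prove that
\begin{equation}
\lim_{\eps\to0}\limsup_{\lambda\to0}\E S_\eps^*=0,\qquad
S_\eps^*=\max\{S(\psi):\psi=\Pi_\eps\psi,\ \|\psi\|\le1\}\ge0 .
\label{goal}
\end{equation}

Fix $\theta\in(0,1)$ and drive the cavity by a standard complex Gaussian vector $\xi$:
\[
\psi=\theta(\eps/\gamma)^{1/2}g(i\eps)\xi .
\]
For fixed $V$, let $\E_0$ be the average over $\xi$. Let $\E_\beta$ be the normalized average with the additional weight $e^{\beta S(\psi)}$, where $\beta=N\eps/\theta^3$. We work on the event where the estimates above hold. Its complement is negligible in all the expectations below, because the quantities averaged there are bounded by powers of $1/\lambda$.

By Eq.~(\ref{local}), $\E_0\|\psi\|^2=\theta^2\Im\tr g\le C\theta^2$. Adding the maximizer $\psi_*$ of Eq.~(\ref{goal}) to $\psi$ amounts to shifting $\xi$ by $\theta^{-1}(\gamma/\eps)^{1/2}(h-i\eps)\psi_*$. The relative entropy of this shift is its squared length, which is at most $2N\eps/\theta^2=2\theta\beta$. The Gibbs variational principle thus gives
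\begin{equation}
\E_\beta S\ \ge\ \beta^{-1}\ln\E_0e^{\beta S}\ \ge\ \E_0S(\psi_*+\psi)-2\theta\ \ge\ S_\eps^*-C\theta .
\label{select}
\end{equation}
The weighted law has relative entropy at most $C\beta$. For a matrix $A\ge0$, the entropy inequality applied to $(\xi,A\xi)/2\|A\|$ yields $\E_\beta(\xi,A\xi)\le C\beta\|A\|+2\Tr A$. Take $A=g^*g$ and $A=g^*Qg$, and use Eqs.~(\ref{local}) and (\ref{shell}). The result is
\begin{equation}
\E_\beta\|\psi\|^2\le C_\theta,\qquad \E_\beta\|Q\psi\|^2\le C_\theta/K .
\label{size}
\end{equation}

Now introduce two real symmetric matrices,
\[
W=\int_\eps^1\Re g(iw)\,dw,\qquad U=\int_\eps^1\Im g(iw)\,dw .
\]
We have $0\le U\le\Lambda=\ln(1/\eps)$. In contrast, $W$ is a regularized multiple of the sign of $h$, and $\|W\|\le\pi/2$ for every $\eps$. This difference is the source of the logarithmic gain. Let $\tilde u$ be $u$ evaluated on $P\psi$, and put
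\[
a=PWv,\qquad \chi(t)=R\tanh(t/R),\qquad X_y=\chi(a_y)\tilde u_y .
\]
Then $\|a\|\le C$ and $|X_y|\le CR$. Write $\partial_y=\partial/\partial V_y$ at fixed $\xi$, so that $\partial_yg=-\lambda^{-1}g1_y1_y^Tg$ and $\partial_y\psi_x=-\lambda^{-1}g_{xy}(i\eps)\psi_y$. Gaussian integration by parts gives
\begin{equation}
\E\E_\beta\sum_y\partial_yX_y=\E\E_\beta\sum_yV_yX_y-\beta\,\E\E_\beta\sum_yX_y\,(\partial_yS-\E_\beta\partial_yS).
\label{ibp}
\end{equation}

Both terms on the right are bounded by $C_{\theta KR}\,n\lambda$, independently of $\eps$. For the second, the Lipschitz property of $S$ and $\|g(i\eps)\|\le1/\eps$ give
\[
\beta\sum_y|\partial_yS|\le C\beta\|\psi\|/(\lambda\eps)=C_\theta\,n\lambda\|\psi\| ,
\]
and Eq.~(\ref{size}) applies.

For the first, regard $a$ and $\varphi=P\psi$ as free variables in the range of $P$. Together they have at most $CKN$ real components. The Gaussian process $(n\lambda)^{-1}\sum_yV_yX_y(a,\varphi)$ has increments of variance at most $C_R(\|a-a'\|^2+\|\varphi-\varphi'\|^2)/N$. The Sudakov--Fernique inequality for processes with equal means \cite{Gauss} compares it with a linear process, whose penalized maximum is explicit. This gives
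\[
\E\sup_{a,\varphi}\Big[\pm\frac1{n\lambda}\sum_yV_yX_y(a,\varphi)-\|a\|^2-\|\varphi\|^2\Big]\le C_RK ,
\]
and the bound follows from Eq.~(\ref{size}).

On the left of Eq.~(\ref{ibp}), $\partial_yX_y=b_y\partial_ya_y+\chi(a_y)\partial_y\tilde u_y$, with $b=\chi'(a)\tilde u$. By Eq.~(\ref{local}), $(Pg)_{y+z,y}=O(\gamma)$ uniformly in $\eps$, so the last term is at most $C_{KR}\lambda|\psi_y|$. It remains to compute $\partial_ya_y$, which has two parts.

Differentiating $W$, and using $\gamma^{-1}(Pg(iw))_{yy}=m_K+O(w)$, we get
\[
\lambda^{-1}(P(\partial_yW)v)_y=-\int_\eps^1\Re\big[\gamma^{-1}(Pg)_{yy}(gv)_y\big]dw=p\,(Uv)_y+\rho_y .
\]
Here $\|\rho\|\le C_K$, because $W$ and $wg(iw)$ are bounded. Differentiating $v$, we get
\[
\lambda^{-1}(PW\partial_yv)_y=-\sum_z\Re\big[\gamma^{-1}\big(PW\,\overline{\nabla_zv}\,T_zg(i\eps)\big)_{yy}\psi_y\big]
=-p\Lambda\,\langle\mathcal Dv\rangle\cdot\psi_y+\rho_y'|\psi_y| .
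\]
Here $\|\rho'\|\le C$, by Eq.~(\ref{erg}) and $\int_\eps^1dw/(w+\eps)=\Lambda+O(1)$. The function $\nabla_zv$ depends on $V$, which is why Eq.~(\ref{erg}) was needed for all $\phi$ at once. Equation (\ref{ibp}) now reads
\begin{equation}
\Big|\E\E_\beta\big[\Lambda^{-1}\langle b\,Uv\rangle-\langle\mathcal Dv\rangle\cdot\langle b\psi\rangle\big]\Big|\le C_{\theta KR}/\Lambda .
\label{stein}
\end{equation}

We have $\|b-u\|\le C(R^{-1}+\|Q\psi\|)$ and $\|U\|\le\Lambda$. So replacing $b$ by $u$ in Eq.~(\ref{stein}) costs at most $C_\theta(R^{-1}+K^{-1/2})$. The same estimate holds with $u$ and $v$ exchanged in $X$ and the weight left unchanged. Since $U$ is symmetric, the unknown term $\langle u\,Uv\rangle$ cancels in the difference of the two. With Eq.~(\ref{select}) we obtain
\[
\limsup_{\lambda\to0}\E S_\eps^*\le C\theta+C_\theta(R^{-1}+K^{-1/2})+C_{\theta KR}/\ln(1/\eps).
\]
Let $\eps\to0$, then $K,R\to\infty$, and then $\theta\to0$. This proves Eq.~(\ref{goal}).

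A reverberant field satisfies $\|(1-\Pi_\eps)\psi\|\le2\eps_\lambda/\eps\to0$, and exchanging $u$ with $v$ changes the sign of $S$. Hence the supremum of $|S|$ over reverberant fields tends to zero in probability. Every sequence $\lambda\to0$ has a subsequence along which this holds almost surely, for a countable $C^1$-dense family of test functions. Along it, choose any reverberant fields. Their laws $\mathcal L_\psi$ are tight. Any limit $\mathcal L$ is translation invariant, has mean intensity at most one, and satisfies
\[
\int\mathcal Dv\,d\mathcal L\cdot\int u\,\psi(0)\,d\mathcal L=\int\mathcal Du\,d\mathcal L\cdot\int v\,\psi(0)\,d\mathcal L
\]
for all $u,v$.

Take for $u$ the functions $\Re\psi(0)$ and $\Im\psi(0)$, cut off at a large radius. The two vectors $\int\mathcal Du\,d\mathcal L$ then span $\mathbb R^2$. So there is a real matrix $\Sigma$ with
\begin{equation}
\int\psi(0)\,v\,d\mathcal L=\Sigma\sum_zf(z)\int\nabla_zv\,d\mathcal L .
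\label{gauss}
\end{equation}
By dominated convergence this extends to smooth $v$ with bounded gradient. Linear $v$ show that $\Sigma$ is the covariance of $\psi(0)$. It is therefore independent of $Z$, and $\Tr\Sigma\le1$. For imaginary exponentials $v$, Eq.~(\ref{gauss}) and its translates are the differential equations which determine the characteristic function of $\mathcal G_\Sigma$. Thus $\mathcal L=\mathcal G_\Sigma$, which proves the positive statement for $d\ge3$.

To identify $\Sigma$ with the limit of $\Sigma(\psi)$, we must show that the intensity is uniformly integrable. Let $d=2$. We claim that for each $\eps$ there is an $\alpha>0$ such that, with probability tending to one,
\begin{equation}
|(b,g(i\eps)b)|\le C\quad\text{for all $b$ with $\|b\|_2=1$ supported on at most $\alpha n$ sites.}
\label{sparse}
\end{equation}
Again $C$ is independent of $\eps$. This suffices, because $\|\Pi_\eps b\|_2^2\le2\eps\Im(b,gb)$. It follows that no reverberant field has more than a fraction $C\eps+o(1)$ of its energy on $\alpha n$ sites.

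Choose $K$ so that $\|g-g_K\|\le1$ in Eq.~(\ref{shell}). Call a Fourier component $q$ of $V$ \emph{bad} if $r_K(q)>R$. Let $k,k'$ lie in the shell, with $k'$ at distance at least $\vartheta$ from $\pm k$. The curve $\omega=E$ and its translate by $k'-k$ then cross transversally at two points. So the two shells overlap within two discs of radius $C_{\vartheta K}\gamma$, which hold a bounded number of wave vectors. For $R$ large, depending on $\vartheta$ and $K$, each $k$ in the shell therefore has at most $CK\vartheta N$ partners $k'$ in the shell with $k'-k$ bad.

The bad part of $PVP/\lambda$ thus has $\sigma^2\le CK\vartheta$. Its components with $|q|\le\lambda$ are negligible as before, and the others have $\mathsf v\le\lambda^c$ by Eq.~(\ref{overlap}). Very likely its norm is at most $2\sigma+o(1)$. Let $\tilde g$ be $g_K$ with the bad components removed. For $\vartheta$ small enough, very likely $\|g-\tilde g\|\le2$.

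For unit vectors $a_1,a_2$ in the shell, the Cauchy--Schwarz inequality shows that the good Fourier components of $\bar a_1a_2$ have total squared length at most $R/n$. Hence $(b,\tilde gb)$ has Lipschitz constant at most $\eps^{-2}(R/N)^{1/2}$ as a function of $V$. By Eq.~(\ref{local}) and $\|g_0\|\le C$, its modulus has median at most $C$. For each fixed $b$, it exceeds $C+1$ with probability at most $\exp(-\eps^4N/2R)$.

This quantity depends on $b$ only through $Pb$, with Lipschitz constant $2/\eps$. The set of vectors $Pb$ in Eq.~(\ref{sparse}) has Gaussian width at most
\[
\E\max_{|A|\le\alpha n}\Big(\sum_{x\in A}|(P\xi)_x|^2\Big)^{1/2}
\le(\alpha n)^{1/4}\Big(\E\sum_x|(P\xi)_x|^4\Big)^{1/4}\le C\alpha^{1/4}(KN)^{1/2}.
\]
By Sudakov's inequality \cite{Gauss}, it contains an $\eps$-net with at most $\exp(C\alpha^{1/2}KN/\eps^2)$ points. For small $\alpha$, a union bound proves Eq.~(\ref{sparse}), and with it Eq.~(\ref{main}).

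To see that $\eps_\lambda$ must tend to zero, let $b$ be a plane wave with $\|b\|_2=1$ and $|D(k)|\le1$, and take $\psi=g(i\eps)b$. By Eq.~(\ref{local}), $|(b,\psi)|\ge c$ and $\|\psi\|_2^2$ is of order $1/\eps$, while $\|\psi_{\rm dir}\|_2\le1$. After normalization, $\|\psi_{\rm dir}\|\le C\sqrt\eps$ and $|\langle e^{-ik\cdot x}\psi\rangle|\ge c\sqrt\eps$. For every cube $Z$, the modulus of $|Z|^{-1}\sum_{z\in Z}e^{-ik\cdot z}\psi(x+z)$ then has spatial mean at least $c\sqrt\eps$. Second moments are bounded, so this passes to any limit of $\mathcal L_\psi$ along which $k$ converges. Under $\mathcal G_\Sigma$ the same mean tends to zero as $Z$ grows, because $\mu$ has no atoms. No limit is therefore of the form $\mathcal G_\Sigma$. Since $\eps$ is arbitrary, the theorem is proved.

Let us now return to the physical setting of Ref.~\cite{PS}, a cavity with a source, small openings and weak absorption. Suppose that
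\[
(H-E+\Gamma)\psi=j_0 ,
\]
where $\Gamma$ is any operator of norm at most a given $o(\gamma)$. It describes absorption, uniform or not, and detuning. Let $j_0$ be supported on a bounded number of prescribed sites whose mutual distances tend to infinity. Its values are arbitrary, so leads of any impedance are included. For fixed $w\in(0,1]$, put $j_1=j_0/\gamma$. Then
\[
\|g(iw)j_1\|\le(1+o(1))\|\psi\|,\qquad \|\psi_{\rm dir}\|\le\|g(i)j_1\|+o(\|\psi\|).
\]
Equations (\ref{weyl}) and (\ref{local}) give $\|g(iw)j_1\|^2=(\pi\nu\gamma/w)(1+o(1))\|j_1\|^2$, for all such $j_1$ at once. Thus $\|\psi_{\rm dir}\|\le(\sqrt w+o(1))\|\psi\|$ for every $w$. With probability tending to one, all normalized solutions are therefore reverberant, for a suitable $\eps_\lambda$. This covers the whole range from isolated resonances to strongly overlapping ones.

The closest earlier statement known to us is that of Backhausz and Szegedy \cite{BS}. They proved, by an entropy inequality on trees, that all approximate eigenvectors of a random regular graph are Gaussian waves with variance at most one. The idea of treating all approximate eigenvectors together is theirs. For the model (\ref{model}), concentration of eigenfunctions near the energy shell, and the use of intersections of planar shells, go back to Ref.~\cite{SSW}. Estimates of the type (\ref{local}), and the diffusion ladder, were established by Black, Drogin and Hern\'andez \cite{BDH} at smaller absorption. We derived the versions above because we need them on a smaller torus and uniformly in $\phi$. For $d\ge3$, delocalization and bulk universality are the subject of the recent Ref.~\cite{new}. Statements about individual eigenfunctions do not by themselves control all superpositions of a growing number of them.

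In summary, in a weakly disordered planar cavity the Pnini--Shapiro statistics holds for each reverberant field in a typical sample. The coupling to the environment and the choice of excitation affect the intensity statistics only through the number (\ref{delta}). The statement holds for all linewidths small compared with the scattering rate, and it fails at any fixed fraction of that rate.

Some questions remain open. For $d\ge3$ we have not proved that $\Tr\Sigma=1$, or even that $\Sigma\ne0$ for every reverberant field. Two shells then overlap in many wave vectors, and the proof of Eq.~(\ref{sparse}) breaks down. We have not treated non-Gaussian disorder, or cavities whose size in mean free paths grows at a prescribed rate. Finally, weak convergence describes only the body of $P(I)$, and says nothing about the log-normal far tails anticipated in Ref.~\cite{PS}.

\end{document}
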